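\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\eps}{\varepsilon}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\fix}{fix}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\tr}{tr}

\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{conj}[prop]{Conjecture}
\newtheorem{lem}[prop]{Lemma}
\numberwithin{equation}{section}

\begin{document}

\title[The constant in the product decomposition theorem]{On the constant in the product decomposition theorem for finite simple groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{20D06, 20D40, 20C33, 20G40}
\keywords{Conjugacy, product decomposition, character ratio, simple group}

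\begin{abstract}
We prove that a finite simple group $G$ of rank $r$ is a product of at most $(1+\eps)L+c(\eps)r$ conjugates of any subset $S$ with $|S|\ge2$, where $L=\log|G|/\log|S|$. The coefficient $1$ is optimal, and the term linear in $r$ is necessary. For groups of Lie type we show, uniformly in the rank and as $L\to\infty$, that $(2+o(1))L$ conjugates cover almost all of $G$, which is best possible, and that $(4+o(1))L$ conjugates cover $G$. We also prove the Fast growth conjecture of Gill, Lifshitz, Pyber and Szab\'o for groups of Lie type, and disprove it for alternating groups.
\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a (nonabelian) finite simple group and $S$ a subset of $G$ with $|S|\ge2$. Write $N(G,S)$ for the least number of conjugates of $S$ whose product is $G$, and put
\[
L=\log|G|/\log|S|.
\]
Counting elements gives $N(G,S)\ge L$. This paper is about the following converse, which was conjectured by Liebeck, Nikolov and Shalev \cite{lns}.

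\begin{thm}[\cite{glps,lif}]\label{t: lns}
There is an absolute constant $c$ such that $N(G,S)\le cL$ for all $G$ and $S$.
\end{thm}

For normal subsets this is a theorem of Liebeck and Shalev \cite{ls01}. Gill, Pyber, Short and Szab\'o \cite{gpss} proved it for groups of Lie type with $c$ depending on the rank. The general case was settled in 2024, by Gill, Lifshitz, Pyber and Szab\'o \cite{glps} for large sets and by Lifshitz \cite{lif} for the rest; see also \cite{dona}. These papers leave the value of $c$ unspecified, even in bounded rank.

We show that the counting bound is asymptotically correct, apart from an error proportional to the rank. Here the \emph{rank} of $G$ is its Lie rank if $G$ is of Lie type, $n$ if $G=A_n$, and $1$ if $G$ is sporadic.

\begin{thm}\label{t: main}
For every $\eps>0$ there is a constant $c=c(\eps)$ such that, if $G$ is a finite simple group of rank $r$ and $S$ is a subset of $G$ with $|S|\ge2$, then
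\[
N(G,S)\le(1+\eps)\frac{\log|G|}{\log|S|}+cr .
\]
\end{thm}

Thus $N(G,S)=(1+o(1))L$ whenever $L/r\to\infty$. In bounded rank this replaces the constant of \cite{gpss} by $1+o(1)$. For alternating groups it applies to all sets of size $n^{o(1)}$; the analogue for the subgroup $\{1,(1\,2)\}$ of $S_n$ is given by the Bene\v{s} network \cite{benes}. Transvections show that $cr$ cannot be replaced by $o(r)$ when $\eps<1$ (Proposition~\ref{p: two}). For groups of Lie type we have a more precise estimate.

\begin{thm}\label{t: lie}
There is an absolute constant $c$ such that $N(G,S)\le L+cr\log(2+L/r)$ whenever $G$ is of Lie type of rank $r$.
\end{thm}

Our next result covers larger sets, and involves no dependence on the rank.

\begin{thm}\label{t: two}
For every $\eps>0$ there is $\delta>0$ such that, if $G$ is a finite simple group of Lie type and $2\le|S|\le|G|^\delta$, then
\begin{enumerate}
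\item[(i)] some product of at most $(2+\eps)L$ conjugates of $S$ has at least $(1-\eps)|G|$ elements;
\item[(ii)] $N(G,S)\le(4+\eps)L$.
\end{enumerate}
The constant $2$ in {\rm(i)} is best possible.
\end{thm}

One might expect $2$ to be the right constant in Theorem~\ref{t: lns} as $L\to\infty$. This is false: in alternating groups $N(G,S)/L$ can tend to $3$ (Proposition~\ref{p: three}). We propose the following.

\begin{conj}\label{c: sharp}
As $L\to\infty$ we have $N(G,S)\le(3+o(1))L$ for all finite simple groups, and $N(G,S)\le(2+o(1))L$ for those of Lie type.
\end{conj}

We have not been able to prove this when $L=O(r)$. In that range our results place the constant for groups of Lie type between $2$ and $4$, and give only the lower bound for alternating groups.

The proof of Theorem~\ref{t: two} yields two further results. The \emph{support} $\supp(g)$ of an element of a classical group is the codimension of the largest eigenspace of a lift of $g$ on the natural module, over the algebraic closure.

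\begin{thm}\label{t: char}
For every $\eps>0$ there is $\delta>0$ such that, if $G$ is a finite simple classical group of dimension $n$, $\chi\in\Irr(G)$ and $\supp(g)\le\delta n$, then
\[
|\chi(g)|/\chi(1)\le\chi(1)^{-(1-\eps)\supp(g)/n}.
\]
\end{thm}

Larsen and Tiep \cite{lt} proved this for all $g$ with a small positive constant in place of $1-\eps$. Sharp exponents were found in \cite{blst} for many elements, but with a multiplicative factor that depends on the rank.

\begin{thm}\label{t: fast}
For every $\eps>0$ there is $\delta>0$ such that, if $A$ and $B$ are subsets of a finite simple group $G$ of Lie type with $|A|,|B|\le|G|^\delta$, then $|BA^g|\ge|B||A|^{1-\eps}$ for some $g$ in $G$.
\end{thm}

This is the Lie type case of the Fast growth conjecture of \cite{glps}. The conjecture fails for alternating groups (Proposition~\ref{p: slow}). By Theorems~\ref{t: lns} and~\ref{t: fast}, in a group of Lie type either $|SS^g|\ge|S|^{2-\eps}$ for some $g$, or $N(G,S)$ is bounded in terms of $\eps$. The exponent obtained in \cite{glps} is $\frac32-\eps$.

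Like \cite{glps,lif}, we study random translates by means of characters. Their approach loses a constant factor in passing from a large product to the whole of $G$. We avoid this loss by making the uncovered set polynomially small, and then squaring its density repeatedly as in \cite{be}. Section~\ref{s: lie} does this for groups of Lie type. Alternating groups, in Section~\ref{s: alt}, also need a weighted second moment estimate and a routing argument. Sections~\ref{s: char} and~\ref{s: two} treat classical groups of large rank, and Section~\ref{s: lower} contains the lower bounds.

Logarithms are natural, maps act on the right, and implied constants are absolute unless a subscript says otherwise.

\section{Proof of Theorem~\ref{t: lie}}\label{s: lie}

Fix a finite simple group $G$ of rank $r$, and a subset $S$ with $|S|\ge2$. The \emph{cost} $w(X)$ of a subset $X$ of $G$ is the least $N\ge0$ such that
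\[
X\subseteq g_0Sg_1S\dotsb Sg_N
\]
for some $g_0,\dots,g_N$ in $G$. The right-hand side is a translate of a product of $N$ conjugates of $S$, so $w(G)=N(G,S)$. Cost is invariant under left and right translation, and $w(XY)\le w(X)+w(Y)$.

Every nontrivial conjugacy class $C$ of $G$ satisfies
\begin{equation}\label{e: minclass}
\log|G|=O(r\log|C|).
\end{equation}
For groups of Lie type this is \cite[Proposition 2.3]{gpss}, and for the others it is clear.

\begin{lem}\label{l: square}
Let $H$ be a subgroup of $G$, and let $X\subseteq H$ satisfy $|H\setminus X|\le|H|^{1-\beta}$, where $0<\beta\le1$. Then $w(H)\le w(X)+O(r\log(2/\beta))$.
\end{lem}

\begin{proof}
Let $y=a^{-1}b$, where $a$ and $b$ are distinct elements of $S$. Then $w(\{1,y^g\})=1$ for all $g$. By Theorem~\ref{t: lns} for conjugacy classes \cite{ls01} and \eqref{e: minclass}, each $x$ in $G$ is a product of $O(r)$ conjugates of $y$. Hence $w(\{1,x\})=O(r)$.

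Put $Z=H\setminus X$. The complement of $X\{1,x\}$ in $H$ is $Z\cap Zx$, whose average size over $x\in H$ is $|Z|^2/|H|$. So we can square the density of the complement at cost $O(r)$. After $k$ such steps the density is at most $|H|^{-2^k\beta}$, and the complement is empty once $2^k\beta>1$.
\end{proof}

The next three facts hold in any finite group $G$. Let $\mu$ be a probability measure on $G$, and let $\pi$ be an irreducible unitary representation with character $\chi$. Put $\pi(\mu)=\sum_x\mu(x)\pi(x)$ and
\[
\lambda_\chi(\mu)=\frac{\EE\,\chi(x^{-1}x')}{\chi(1)}=\frac{\|\pi(\mu)\|_{HS}^2}{\chi(1)}\in[0,1],
\]
where $x$ and $x'$ are independent with law $\mu$. For the uniform measure on a set $X$ we write $\lambda_\chi(X)$. Fourier inversion gives an orthogonal decomposition $|G|\mu=\sum_\chi F_\chi$, where $F_\chi(x)=\chi(1)\tr(\pi(\mu)\pi(x)^{-1})$, and
\begin{equation}\label{e: norms}
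\frac1{|G|}\sum_x|F_\chi(x)|^2=\chi(1)^2\lambda_\chi(\mu),\qquad
\max_x|F_\chi(x)|\le\chi(1)^2\lambda_\chi(\mu)^{1/2}.
\end{equation}
Consequently, if $\mu$ is supported on $X$, then
\begin{equation}\label{e: support}
\sum_\chi\chi(1)^2\lambda_\chi(\mu)=|G|\sum_x\mu(x)^2\ge\frac{|G|}{|X|}.
\end{equation}
Finally, let $\nu$ be the law of $x_0g_1x_1\dotsb g_Nx_N$, where the $g_i$ are fixed and the $x_i$ are independent with laws $\mu_i$. By Schur's lemma the average of $\pi(g)M\pi(g)^{-1}$ over $G$ is the scalar $\tr M/\chi(1)$. So averaging over $g_1,\dots,g_N$ gives
\begin{equation}\label{e: mult}
\EE\,\lambda_\chi(\nu)=\lambda_\chi(\mu_0)\dotsb\lambda_\chi(\mu_N).
\end{equation}
This is the generalised Frobenius formula of \cite{glps}.

We quote two results about simple groups.

\begin{thm}[{\cite[Theorem A]{lt}}]\label{t: lt}
There is $c>0$ such that $|\chi(g)|\le\chi(1)^{1-c\log|g^G|/\log|G|}$ for all finite simple groups $G$ of Lie type, $\chi\in\Irr(G)$ and $g\in G$.
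\end{thm}

\begin{thm}[\cite{ls05a,ls05b}]\label{t: zeta}
For a finite simple group $G$, put $\zeta(t)=\sum_{\chi\ne1}\chi(1)^{-t}$. Then $\zeta(2)\to0$ as $|G|\to\infty$. For any fixed $t>0$, we have $\zeta(t)\to0$ as $G$ runs over groups of Lie type of rank tending to infinity.
\end{thm}

\begin{prop}\label{p: fill}
Let $0<\gamma\le1$ and $0<\eps\le\frac14$. Suppose that $T\subseteq S$, that $|T|\ge2$, and that $|\chi(a^{-1}b)|\le\chi(1)^{1-\gamma/r}$ for all distinct $a,b\in T$ and all $\chi\in\Irr(G)$. Then every nonempty subset $X$ of $G$ satisfies
\[
w(G)\le w(X)+\frac{\log(|G|/|X|)+\eps\log|G|}{(1-\eps)\log|T|}+O\big(\gamma^{-1}r\log(1/\eps)\big).
\]
\end{prop}

\begin{proof}
Put $p=1/|T|$, $\theta=\chi(1)^{-\gamma/r}$ and $\kappa=1/(8\log(3/\eps))$. Then $\lambda_\chi(T)\le p+(1-p)\theta$. We claim that
\begin{equation}\label{e: types}
\lambda_\chi(T)\le p^{1-\eps}\qquad\text{or}\qquad\lambda_\chi(T)\le\theta^\kappa .
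\end{equation}
If $\theta\le\eps p/2$ then $\lambda_\chi(T)\le2^\eps p\le p^{1-\eps}$. Otherwise $\lambda_\chi(T)\le3\theta/\eps$, which is at most $\theta^{1/2}$ if $\theta\le\eps^2/9$. For $\theta\ge\eps^2/9$, convexity gives $\log(1/\theta)\le4(1-\theta)\log(3/\eps)$, and so $\lambda_\chi(T)\le(1+\theta)/2\le e^{-(1-\theta)/2}\le\theta^\kappa$. This proves \eqref{e: types}.

Let $I_1$ be the set of nontrivial characters satisfying the first inequality in \eqref{e: types}, and let $I_2$ be the set of the other nontrivial characters. By Theorem~\ref{t: zeta} there is an absolute constant $t\ge10$ with $\zeta(t-2)\le\frac18$. Put
\[
N=\left\lceil\frac{\log(|G|/|X|)+\eps\log|G|}{(1-\eps)\log|T|}+\frac{2tr}{\gamma\kappa}\right\rceil .
\]
Define $\nu$ as in \eqref{e: mult}, with $\mu_0$ uniform on $X$ and the other $\mu_i$ uniform on $T$. Since $\sum_\chi\chi(1)^2\lambda_\chi(X)=|G|/|X|$, we obtain
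\[
\EE\sum_{\chi\in I_1}\chi(1)^2\lambda_\chi(\nu)\le\frac{|G|}{|X|}\,p^{(1-\eps)N}\le\frac{|G|^{-\eps}}{32},
\qquad
\EE\sum_{\chi\in I_2}\chi(1)^2\lambda_\chi(\nu)^{1/2}\le\frac18 .
\]
Choose the $g_i$ so that the two sums are at most $\frac18|G|^{-\eps}$ and $\frac12$ respectively. By \eqref{e: norms}, $|G|\nu=1+F_1+F_2$, where $F_1$ has mean square at most $\frac18|G|^{-\eps}$ and $|F_2|\le\frac12$ everywhere. Wherever $\nu$ vanishes we have $|F_1|\ge\frac12$, so $\nu$ vanishes on at most $|G|^{1-\eps}$ elements. The support of $\nu$ has cost at most $w(X)+N$, and Lemma~\ref{l: square} finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t: lie}]
By Theorem~\ref{t: lt} and \eqref{e: minclass}, Proposition~\ref{p: fill} applies with $T=S$ and an absolute constant $\gamma$. Take $X=\{1\}$ and $\eps=\min\{\frac14,r/L\}$, and note that $\frac{1+\eps}{1-\eps}L\le L+3r$.
\end{proof}

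\section{Proof of Theorem~\ref{t: main}}\label{s: alt}

By Theorem~\ref{t: lie} we need only consider $G=A_n$. If $|S|\ge n^\eta$ then Theorem~\ref{t: lns} gives $w(G)=O(n/\eta)$. It is therefore enough to show that $w(G)\le(1+o(1))L$ along any sequence of pairs $(A_n,S)$ for which
\[
\ell:=\log|S|=o(\log n).
\]
Fix such a sequence, and note that $L\sim n\log n/\ell$ and $n=o(L)$. In this section $\eps\in(0,\frac1{10})$ is fixed and $n$ is sufficiently large. We write $\fix(u)$ for the number of fixed points of $u$.

We use two known character bounds.

\begin{thm}\label{t: sym}
The following hold for large $n$.
\begin{enumerate}
\item[(i)] \cite{las} If $u\in S_n$ has no fixed points then $|\chi(u)|\le\chi(1)^{2/3}$ for all $\chi\in\Irr(S_n)$.
\item[(ii)] \cite{msp}, \cite[Theorem 2.2]{lif} If $u\in A_n$ moves $s$ points then $|\chi(u)|\le\chi(1)^{1-cs/(n\log n)}$ for all $\chi\in\Irr(A_n)$, where $c>0$ is absolute.
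\end{enumerate}
\end{thm}

\begin{lem}\label{l: restrict}
If $u\in S_n$, $\chi\in\Irr(S_n)$ and $\chi(1)^2\ge n^{\fix(u)+\eps n}$, then $|\chi(u)|\le n^{-\eps n/10}\chi(1)$.
\end{lem}

\begin{proof}
Put $f=\fix(u)$, and note that $n-f\ge\eps n$. Let $\psi\otimes\psi'$ be a constituent of the restriction of $\chi$ to $S_{n-f}\times S_f$. Frobenius reciprocity gives $\chi(1)\le2^n\psi(1)\psi'(1)$, and $\psi'(1)\le n^{f/2}$. So $\psi(1)\ge2^{-n}n^{\eps n/2}$. By Theorem~\ref{t: sym}(i), $|\psi(u)|/\psi(1)\le\psi(1)^{-1/3}\le n^{-\eps n/10}$. Now sum over the constituents.
\end{proof}

\begin{lem}\label{l: return}
Let $u_1,\dots,u_m$ be independent random elements, each uniform on some conjugacy class of $A_n$. Let $V$ be the set of points fixed by $u_1\dotsb u_m$ but not by every $u_t$. Then $\PP(|V|\ge\eps n)\le n^{-\eps n/20}$.
\end{lem}

\begin{proof}
Let $s_t$ be the number of points moved by $u_t$, and put $p_t=u_1\dotsb u_t$. Let $t_0$ be the largest index with $\sum_{t\ge t_0}s_t\ge n^{3/2}$, or $1$ if there is none. In either case $\sum_{t\ge t_0}s_t\le2n^{3/2}$. Say that a point $v$ \emph{returns} at time $t$ if $vp_{t-1}\ne v=vp_t$. Each $v\in V$ returns at some time, and after its last return it is fixed by all the remaining factors.

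Suppose that the last return of $v$ is before $t_0$. Then $t_0>1$ and $v$ is fixed by all $u_t$ with $t\ge t_0$. A given set of $k$ points is fixed pointwise by $u_t$ with probability at most $e^{-ks_t/n}$. So the probability that $\eps n/2$ points of $V$ are of this kind is at most $2^n\exp(-\eps n^{3/2}/2)$.

It remains to count the returns at times $t\ge t_0$. Condition on $u_1,\dots,u_{t-1}$. The arcs $(vp_{t-1},v)$ with $vp_{t-1}\ne v$ form disjoint cycles, so we can split them into three classes, each consisting of vertex-disjoint arcs. Let $R_{t,j}$ be the number of arcs $(a,b)$ in the $j$th class with $au_t=b$. For $k$ given disjoint arcs, the probability that all of them satisfy $au_t=b$ is at most
\[
\frac{2s_t^k}{n(n-1)\dotsb(n-2k+1)}\le(2e^2s_t/n^2)^k\qquad(k\ge1).
\]
Hence the conditional expectation of $(1+\sqrt n)^{R_{t,j}}=\sum_k\binom{R_{t,j}}kn^{k/2}$ is at most $\exp(2e^2s_t/\sqrt n)$. So $R_j=\sum_{t\ge t_0}R_{t,j}$ satisfies $\EE(1+\sqrt n)^{R_j}\le e^{30n}$, and
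\[
\PP(R_j\ge\eps n/6)\le e^{30n}n^{-\eps n/12}.
\]
Adding the four probabilities gives the result.
\end{proof}

We can now reach a large set without wasting conjugates.

\begin{prop}\label{p: large}
There is a subset $X$ of $G$ with $w(X)\le(1+o(1))L$ and $|X|\ge|G|^{1-o(1)}$.
\end{prop}

\begin{proof}
Put $K=\sqrt{\ell\log n}$, $m=\lceil Kn/\ell\rceil$ and $M=\lceil(\log n)/K\rceil$. Then $K\to\infty$, $\ell=o(K)$, $K=o(\log n)$ and $mM\sim L$.

For $x\in S$ let $c_i(x)$ be the number of elements of $S$ that agree with $x$ on $1,\dots,i$, and define $\omega_i(x)=\log(c_{i-1}(x)/c_i(x))$. Thus $\omega_i(x)\ge0$ and $\sum_i\omega_i(x)=\ell$. For any $x\in S$ and any set $I$ of points,
\begin{equation}\label{e: weights}
\frac1{|S|}\sum_{x'\in S,\ x'|_I=x|_I}\exp\Big(\sum_{i\in I}\omega_i(x')\Big)\le1 .
\end{equation}
To see this, choose the images of $1,2,\dots$ in turn. Copy $x$ when $i\in I$, use the conditional distribution in $S$ when $i\notin I$, and abort if no element of $S$ is consistent with the choices. The contribution of $x'$ to \eqref{e: weights} is $\prod_{i\notin I}c_i(x')/c_{i-1}(x')$, which is the probability that this process produces $x'$.

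Let $g_1,\dots,g_m$ be independent and uniform in $G$. For $\mathbf x=(x_1,\dots,x_m)\in S^{\times m}$ and a point $v$, put
\[
y(\mathbf x)=g_1x_1\dotsb g_mx_m,\qquad v_t=vg_1x_1\dotsb x_{t-1}g_t,\qquad W_{\mathbf x}(v)=\sum_t\omega_{v_t}(x_t).
\]
Call $\mathbf x$ \emph{balanced} if $W_{\mathbf x}(v)\ge(1-\eps)K$ for all but at most $\eps n$ points $v$. For fixed $\mathbf x$ and $v$, the points $v_t$ are independent and uniform. So $W_{\mathbf x}(v)$ has mean $m\ell/n\ge K$ and variance at most $m\ell^2/n=o(K^2)$. Hence $\mathbf x$ is balanced with probability $1-o(1)$.

Now let $\mathbf x$ and $\mathbf x'$ be independent and uniform. We have
\[
y(\mathbf x')y(\mathbf x)^{-1}=u_1\dotsb u_m,\qquad u_t=a_tx_t'x_t^{-1}a_t^{-1},\qquad a_t=g_1x_1\dotsb x_{t-1}g_t .
\]
Given $\mathbf x$ and $\mathbf x'$, the $a_t$ are independent and uniform in $G$, so Lemma~\ref{l: return} applies to the $u_t$. Let $J$ be the set of points fixed by every $u_t$. A point $v$ lies in $J$ exactly when $x_t'$ and $x_t$ agree at $v_t=va_t$ for all $t$, and then $W_{\mathbf x'}(v)=\sum_t\omega_{v_t}(x'_t)$. Fix the $g_t$, the tuple $\mathbf x$ and a set $J_0$ of points. Applying \eqref{e: weights} in each coordinate gives
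\[
\EE\Big[1_{J\supseteq J_0}\exp\sum_{v\in J_0}W_{\mathbf x'}(v)\Big]\le1 .
\]
If $\mathbf x'$ is balanced then the sum in the exponent is at least $K|J_0|-2\eps Kn$. Summing over $J_0$ and using Lemma~\ref{l: return}, we obtain
\[
\EE\Big[1_{\mathbf x'\text{ balanced}}\;e^{K\fix(u_1\dotsb u_m)}\Big]\le2^ne^{3\eps Kn}+e^{Kn}n^{-\eps n/20}\le2^{n+1}e^{3\eps Kn}.
\]
Choose the $g_t$ so that at least half of the tuples are balanced and the expectation over $\mathbf x,\mathbf x'$ is at most twice this bound. Let $\mu$ be the law of $y(\mathbf x)$ for a uniform balanced $\mathbf x$, and let $Y$ be its support. Then $w(Y)\le m$, and independent $y,y'$ with law $\mu$ satisfy
\[
\EE\,e^{K\fix(y^{-1}y')}\le e^{4\eps Kn}.
\]

Regard $\mu$ as a measure on $S_n$. Let $\chi\in\Irr(S_n)$ and write $\chi(1)^2=n^{\theta n}$, so that $0\le\theta\le1$. By Lemma~\ref{l: restrict} and Markov's inequality,
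\[
\lambda_\chi(\mu)\le\PP\big(\fix(y^{-1}y')>(\theta-\eps)n\big)+n^{-\eps n/10}\le2e^{-(\theta-5\eps)Kn}.
\]
Since $KM\ge\log n$ and $\lambda_\chi(\mu)\le1$, it follows that $\chi(1)^2\lambda_\chi(\mu)^M\le2^Mn^{5\eps n}$. There are at most $2^n$ characters. So by \eqref{e: support} and \eqref{e: mult} there are $h_2,\dots,h_M\in S_n$ with
\[
|Yh_2Y\dotsb h_MY|\ge n!\,n^{-6\eps n}.
\]
Multiply each odd $h_i$ by a transposition. This changes each element of the product by at most $M$ transpositions, so it reduces the size by a factor of at most $n^{2M}$. We obtain a subset of $G$ of cost at most $mM$ and size at least $n^{(1-7\eps)n}$. Since $\eps$ is arbitrary, the result follows.
\end{proof}

To pass from $X$ to $G$ when the elements of $S$ are close together, we need a cheap set that connects any two large sets. The construction borrows from the theory of switching networks \cite{benes,pinsker}. A \emph{switch} is a set $\{1,\tau\}$ with $\tau$ a transposition.

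\begin{lem}\label{l: connect}
There is a subset $Y$ of $S_n$ such that $XY\cap X'\neq\emptyset$ whenever $X,X'\subseteq S_n$ have size at least $n^{(1-\eps^3/4)n}$, and such that $Y$ is a product, in some order, of
\begin{itemize}
\item $O_\eps(n)$ switches;
\item $O(n^{1-\eps^2}/\eps)$ subgroups $\Sym(\Omega)$ with $|\Omega|=2\lceil n^{\eps^2}\rceil$;
\item three subgroups $\Sym(W)$ with $|W|=3\lfloor3\eps n\rfloor$.
\end{itemize}
\end{lem}

\begin{proof}
Put $d=\lceil n^{\eps^2}\rceil$ and $v=\lfloor n/2d\rfloor$. By \cite{mss} there is a $d$-regular bipartite multigraph with $v$ vertices on each side whose nontrivial eigenvalues have absolute value at most $2\sqrt d$. The number of edges between a set $U$ of left vertices and a set $U'$ of right vertices is then at most $d|U||U'|/v+2\sqrt{d|U||U'|}$. This has the following consequence.
\begin{itemize}
\item[$(*)$] If $|U|>32v/d$, then any three quarters of the edges at $U$ reach more than half of the right vertices.
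\end{itemize}

Identify $2dv$ of the $n$ points with the pairs $(e,\pm)$, where $e$ is an edge. The \emph{base} of such a point is the left end of $e$. Group these points into blocks of size $2d$ according to the left end of $e$, and let $H_1$ be the direct product of the symmetric groups on the blocks. Define $H_2$ in the same way using right ends.

A \emph{route} for a pair of points $(a,a')$ consists of a colour $j\in\{1,\dots,16\}$ and two edges $e$ and $e'$ with a common right end, whose left ends are the bases of $a$ and $a'$. The route \emph{occupies} the triples $(e,+,j)$ and $(e',-,j)$. Suppose that disjoint pairs $(a_i,a_i')$ have routes of one colour that occupy distinct triples. Choose $h\in H_1$ sending each $a_i$ to $(e_i,+)$ and each $a_i'$ to $(e_i',-)$, and let $\tau\in H_2$ interchange these images for each $i$. Then
\begin{equation}\label{e: route}
\prod_i(a_i\ a_i')=h\tau h^{-1}\in H_1H_2H_1 .
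\end{equation}

We build $z\in X$ and $z'\in X'$ by choosing the images of $i=1,\dots,n$ in turn. At stage $i$, call a value \emph{popular} for $X$ if it is the image of $i$ under a proportion at least $1/(2n)$ of the elements of $X$ consistent with the earlier choices. Popular values account for at least half of these elements. Define popular values for $X'$ likewise. Call the stage \emph{good} if each set has at least $100v$ popular values.

At a good stage we choose popular values $a=iz$ and $a'=iz'$, together with a route for $(a,a')$ that occupies new triples. This is possible for the following reason. The bases of the popular values for $X$ form a set $U$ with $|U|\ge(100v-2d)/2d>32v/d$. Each point is used as $a$ at most once, so at most $2d|U|$ triples $(e,+,j)$ with $e$ at $U$ are occupied. Hence for all but at most seven colours $j$, three quarters of the edges $e$ at $U$ have $(e,+,j)$ unoccupied. The same holds for $X'$ and the triples $(e',-,j)$. Some colour serves for both, and $(*)$ supplies a common right end.

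At any other stage we choose the most frequent values. For one of the two sets this retains a proportion at least $1/(200v)$ of the consistent elements. So if $b$ stages are not good, then
\[
n^{(2-\eps^3/2)n}\le|X||X'|\le(2n)^{2n}(50/d)^b ,
\]
which gives $b\le\eps n$.

Thus $\sigma=z^{-1}z'$ has routes for all but $\eps n$ of its arcs $(a,a\sigma)$. Cut the cycles of $\sigma$ at the arcs without routes. With at most $2\eps n$ further cuts we can ensure that every resulting path or cycle has at most $k=\lceil1/\eps\rceil$ points. Close each path into a cycle. The resulting permutation $\sigma'$ differs from $\sigma$ in at most $3\eps n$ points. Each of its cycles can be written as
\[
(a_1\ \dots\ a_j)=(a_{j-1}\ a_j)\dotsb(a_1\ a_2),
\]
where each $(a_i,a_{i+1})$ has a route. Separating these transpositions by position in the cycle and by colour, and using \eqref{e: route}, we find that $\sigma'\in(H_1H_2H_1)^{16k}$.

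It remains to produce every permutation $\beta$ that moves at most $p=\lfloor3\eps n\rfloor$ points. Take disjoint sets $W_1$ and $W_2$ of sizes $p$ and $2p$, with union $W$. Join each point outside $W$ to $D$ independent random points of $W_2$. The probability that Hall's condition fails for some set of at most $p$ points is at most
\[
\sum_{s=1}^p\binom ns\binom{2p}s\Big(\frac s{2p}\Big)^{Ds}\le\sum_{s\ge1}\Big(\frac{e^2n}{2^{D-1}p}\Big)^s,
\]
which is less than $1$ for some $D=O_\eps(1)$. Fix a graph for which the condition holds. Let $\Pi$ be the product of $\Sym(W)$, followed by one switch for each edge of this graph. Any set $E$ of at most $p$ points is mapped into $W$ by an element of $\Pi$: first move $E\cap W$ into $W_1$, and then use a matching of $E\setminus W$ into $W_2$. Hence $\beta\in\Pi\Sym(W)\Pi^{-1}$.

The set $Y=(H_1H_2H_1)^{16k}\,\Pi\Sym(W)\Pi^{-1}$ does not depend on $X$ and $X'$, and it contains $z^{-1}z'$, as required.
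\end{proof}

\begin{proof}[Proof of Theorem~\ref{t: main}]
Let $X$ be as in Proposition~\ref{p: large}. It suffices to show that $w(G)\le w(X)+O(\eps L)$. The \emph{distance} between two permutations is the number of points at which they differ. Let $T$ be a maximal subset of $S$ whose elements are at pairwise distance at least $\log^2n$.

Suppose first that $|T|\ge|S|^{1/2}$. By Theorem~\ref{t: sym}(ii), Proposition~\ref{p: fill} applies with $\gamma=1$. It gives $w(G)\le w(X)+O(\eps L)+O_\eps(n)$, which suffices because $n=o(L)$.

Suppose instead that $|T|<|S|^{1/2}$. Then some $x_0\in T$ is within distance $\log^2n$ of every element of a set $T'\subseteq S$ with $|T'|>|S|^{1/2}$. The elements of $x_0^{-1}T'$ together move at most $|S|\log^2n=n^{o(1)}$ points. Apply Theorem~\ref{t: lns} to this set inside a smaller alternating group. We obtain
\begin{equation}\label{e: sub}
w(\Alt(\Omega))=O(|\Omega|\log|\Omega|/\ell)\qquad\text{whenever }|\Omega|\ge n^{\eps^2}.
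\end{equation}

Next take $y\ne1$ with $w(\{1,y\})=1$, and a $3$-cycle $h$ that does not commute with $y$. Then $y'=y^{-1}y^h$ is a nontrivial element of a natural subgroup $A_6$, and $w(\{1,y'\})\le2$. Since $A_6$ is simple, $w(\{1,\tau\})=O(1)$ for every $3$-cycle or double transposition $\tau$.

Let $\Sigma$ be the copy of $S_{n-2}$ in $G$ in which the odd permutations are multiplied by $(n-1\ \,n)$. Let $Y\subseteq\Sigma$ be given by Lemma~\ref{l: connect}. By \eqref{e: sub} and the previous paragraph,
\[
w(Y)=O_\eps(n)+O\Big(\frac{n^{1-\eps^2}}\eps\cdot\frac{n^{\eps^2}\eps^2\log n}\ell\Big)+O\Big(\frac{\eps n\log n}\ell\Big)=O(\eps L).
\]
Some translate of $X$ meets $\Sigma$ in a set $X_0$ of size at least $|X|/n^2\ge|\Sigma|^{1-o(1)}$. Lemma~\ref{l: connect}, applied to $X_0$ and $\Sigma\setminus X_0Y$, shows that $|\Sigma\setminus X_0Y|\le|\Sigma|^{1-\eps^3/5}$. By Lemma~\ref{l: square},
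\[
w(\Sigma)\le w(X)+O(\eps L)+O_\eps(n).
\]
Finally, $A_j=A_{j-1}\prod_{i<j}\{1,\tau_i\}$, where $\tau_i\in A_j$ is a $3$-cycle sending $j$ to $i$. Since $A_{n-2}\le\Sigma$, we have $w(G)\le w(\Sigma)+O(n)$.
\end{proof}

\section{Character ratios in classical groups}\label{s: char}

Let $G$ be a simple classical group whose natural module $V$ has large dimension $n$ over a field of order $Q$. Let $I$ be $GL(V)$ in the linear case, and otherwise the isometry group of the relevant nondegenerate form. Let $Z$ be the group of scalars in $I$, and write $G=\hat G/Z$, where $\hat G$ is normal in $I$ of index at most $Q^2$. Put $R=Q$ in the linear case and $R=Q^{1/2}$ otherwise. Then $|G|$ and $|I|$ are both $R^{n^2+O(n)}$. We set $P=|G|^{1/n}=R^{n+O(1)}$.

For $g\in G$, let $s(g)$ be the least value of $\rk(y-1)$ over the lifts $y\in\hat G$ of $g$. If $\supp(g)<n/2$ then the dominant eigenvalue belongs to $Z$, so $s(g)=\supp(g)$. In general $\supp(g)\le s(g)\le2\supp(g)$. We need the estimates
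\begin{equation}\label{e: facts}
|\Irr(G)|=|G|^{O(1/n)},\qquad|g^G|\ge P^{cs(g)},\qquad\#\{g:s(g)=s\}\le R^{2ns+2s^2},
\end{equation}
where $c>0$ is absolute. For the first see \cite{fg}, and for the second \cite[Section 6]{lt}. The third follows by counting maps of rank $s$, using the fact that $\im(y-1)=\ker(y-1)^\perp$ for an isometry $y$.

As in \cite{lt}, we derive character bounds from estimates for a random walk.

\begin{lem}\label{l: step}
Let $y,z\in\hat G$, with $\rk(y-1)=s$, $1\le s\le n/10$ and $\dim\ker(z-1)=f$. For $h$ uniform in $\hat G$ and $|\Delta|\le s$,
\[
\PP\big(\dim\ker(zy^h-1)=f+\Delta\big)\le R^{-(s+\Delta)f+O(s^2)}.
\]
\end{lem}

\begin{proof}
Put $A=z-1$, $B_0=1-y^{-1}$ and $B=B_0^h$, so that $zy^h-1=(A+B)y^h$. Let $e=\dim(\im A\cap\im B)$, and let $e^*$ be the same quantity for the dual maps. Factoring $A+B$ through $\im A\oplus\im B$ gives
\[
\rk(A+B)\ge\rk A+\rk B-e-e^*.
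\]
So our event implies that $e+e^*\ge k$, where $k=s+\Delta$. If there is a form then $e^*=e$.

In the linear case, there are then $a,b\le s$ with $a+b=k$ such that $h$ maps $a$ independent vectors of $\im B_0$ into $\im A$, and $b$ independent covectors of $\im B_0^*$ into $\im A^*$. If there is a form, then $h$ maps $\lceil k/2\rceil$ independent vectors of $\im B_0$ into $\im A$. Let $j$ be the length of the tuple in question. There are $Q^{O(s^2)}$ choices for the tuple, and at most $Q^{j(n-f)}$ admissible images.

Each member of the tuple has at least $Q^{n-O(s)}$ images under the stabiliser in $I$ of the earlier members. In the linear case, one sees this using transvections. If there is a form, place the tuple in a nondegenerate subspace $U$ of dimension at most $2s$. By Witt's lemma we may add to the given member any singular vector of $U^\perp$.

Hence the $\hat G$-orbit of the tuple has size at least $Q^{jn-O(s^2)}$. The probability is therefore at most $Q^{-jf+O(s^2)}$, and $Q^j\ge R^k$.
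\end{proof}

\begin{lem}\label{l: moment}
Let $g\in G$ with $1\le s=s(g)\le n/10$. Let $m$ be a positive integer such that $u=ms/n\le2$. Then every $\chi\in\Irr(G)$ satisfies
\[
\chi(1)^2\big(|\chi(g)|/\chi(1)\big)^{2m}\le|G|^{(1-u)^2+O(s/n)}.
\]
\end{lem}

\begin{proof}
Let $y$ be a lift of $g$ with $\rk(y-1)=s$. Let $y_1,\dots,y_{2m}$ be independent random $\hat G$-conjugates of $y$ and $y^{-1}$ alternately. By the Frobenius formula,
\[
|\hat G|\,\PP(y_1\dotsb y_{2m}=1)=\sum_{\psi\in\Irr(\hat G)}\psi(1)^2\big(|\psi(y)|/\psi(1)\big)^{2m},
\]
and the quantity to be bounded is one of the terms of this sum.

Put $f_t=\dim\ker(y_1\dotsb y_t-1)$ and $\Delta_t=f_t-f_{t-1}$, so that $|\Delta_t|\le s$. If the product is trivial then $f_0=f_{2m}=n$, and so $f_t\ge n-s\min\{t,2m-t\}$. Hence
\[
\sum_{t=1}^{2m}f_{t-1}\ge2mn-m^2s,\qquad\sum_{t=1}^{2m}\Delta_tf_{t-1}=-\frac12\sum_{t=1}^{2m}\Delta_t^2\ge-ms^2 .
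\]
By Lemma~\ref{l: step}, each of the at most $(2s+1)^{2m}$ such sequences $(f_t)$ has probability at most $R^{-2mns+m^2s^2+O(ms^2)}$. Multiplying by $|\hat G|$ gives the bound $R^{(n-ms)^2+O(ns)}$.
\end{proof}

Lemma~\ref{l: moment} is sharp for characters of large degree. We reach the others by taking tensor powers, a device used in \cite{glt}, whose main result we also need.

\begin{thm}[{\cite[Theorem 1.3]{glt}}]\label{t: glt}
For every $\eps>0$ there is $\eta>0$ such that, if $G$ is a finite simple classical group and $|C_G(h)|\le|G|^\eta$, then $|\chi(h)|\le\chi(1)^\eps$ for all $\chi\in\Irr(G)$.
\end{thm}

\begin{proof}[Proof of Theorem~\ref{t: char}]
Assume that $\eps<\frac14$, let $\eta$ be as in Theorem~\ref{t: glt}, and let $\delta$ be small in terms of $\eps$ and $\eta$. We may suppose that $\chi\ne1$ and that $s=s(g)\ge1$, so $n\ge1/\delta$. Put $\rho=|\chi(g)|/\chi(1)$.

Suppose first that $\chi(1)\ge|G|^{\eta/16}$. Lemma~\ref{l: moment} with $m=\lceil n/s\rceil$ gives $\rho^{2m}\le|G|^{O(\delta)}\chi(1)^{-2}$. Hence $\rho\le\chi(1)^{-(1-\eps)s/n}$.

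Otherwise, choose $k$ so that $D=\chi(1)^k$ lies between $|G|^{\eta/8}$ and $|G|^{\eta/4}$. The proportion of elements $h$ with $|C_G(h)|>|G|^\eta$ is at most $|\Irr(G)||G|^{-\eta}\le D^{-2}$. So Theorem~\ref{t: glt} gives $\langle\chi^k,\chi^k\rangle\le D^{2\eps}+1$, and every constituent of $\chi^k$ has multiplicity at most $2D^\eps$. The constituents of degree less than $D^{1-2\eps}$ therefore contribute at most $2|\Irr(G)|D^{1-\eps}$ to the degree of $\chi^k$. The first case applies to the others. It follows that
\[
\rho^k\le2|\Irr(G)|D^{-\eps}+D^{-(1-3\eps)s/n}\le2D^{-(1-3\eps)s/n}\le D^{-(1-4\eps)s/n},
\]
where the last step uses $D^{\eps/n}\ge P^{\eps\eta/8}\ge2$. Take $k$th roots and rescale $\eps$.
\end{proof}

\section{Proof of Theorems~\ref{t: two} and \ref{t: fast}}\label{s: two}

Let $A$ be a nonempty subset of $G$ and $C$ a conjugacy class. Throughout this section $a$ and $a'$ are independent and uniform in $A$. We define
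\[
p_A(C)=\PP(ay\in A)=\frac{|A|}{|C|}\,\PP(a^{-1}a'\in C),
\]
where $y$ is uniform in $C$. The next lemma says that small sets expand almost as well as they would in a tree.

\begin{lem}\label{l: expand}
For every $\eps>0$ there is $\delta>0$ with the following property. Let $G$ be as in Section~\ref{s: char}, and let $|A|\le|G|^\delta$ and $1\le s\le\delta n$. Then
\begin{enumerate}
\item[(i)] $p_A(g^G)\le P^{-(1-\eps)s}$ whenever $s(g)=s$;
\item[(ii)] $\PP\big(s(a^{-1}a')=s\big)\le P^{(1+\eps)s}/|A|$.
\end{enumerate}
\end{lem}

\begin{proof}
Assume that $\eps<1$. Column orthogonality gives
\[
p_A(g^G)=\sum_\chi\frac{|A|}{|G|}\chi(1)^2\lambda_\chi(A)\cdot\frac{\overline{\chi(g)}}{\chi(1)} .
\]
By \eqref{e: support} this is a weighted average of character ratios. The characters with $\chi(1)^2<|G|^{1-\eps^2/2}$ have total weight at most $|A||\Irr(G)||G|^{-\eps^2/2}\le|G|^{-\delta}\le P^{-s}$.

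For any other character, apply Lemma~\ref{l: moment} with $\eps/2\le u\le\eps/2+\delta$. This gives
\[
\big(|\chi(g)|/\chi(1)\big)^{2m}\le|G|^{-2u+u^2+\eps^2/2+O(\delta)}\le|G|^{-2u(1-\eps)},
\]
that is, $|\chi(g)|/\chi(1)\le P^{-(1-\eps)s}$. Hence $p_A(g^G)\le2P^{-(1-\eps)s}\le P^{-(1-2\eps)s}$.

By \eqref{e: facts}, at most $P^{(2+\eps)s}$ elements have $s(g)=s$. Summing over their classes gives (ii) with $3\eps$ in place of $\eps$. Now rescale $\eps$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t: two}]
Let $\eps$ be small. By Theorem~\ref{t: main}, $N(G,S)\le2L$ unless $L=O(r)$. Since $L\ge1/\delta$, we may therefore assume that $G$ is classical of large dimension $n$, and that $L=O(n)$.

Let $\delta_0$ be small enough for Theorem~\ref{t: char} and Lemma~\ref{l: expand}. By Theorem~\ref{t: lt} and \eqref{e: facts} there is $c_0=c_0(\eps)>0$ such that $|\chi(g)|\le\chi(1)^{1-c_0}$ whenever $s(g)>\delta_0n$. Take $\delta\le\min\{\delta_0,c_0\}$. Put $\alpha=n/L$ and $d=(1-2\eps)\alpha$, so that $|S|=P^\alpha$ and $\alpha\le\delta n$.

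Let $\chi\ne1$. Every $g$ with $s(g)\ge d$ satisfies $|\chi(g)|/\chi(1)\le\chi(1)^{-(1-\eps)d/n}$. Lemma~\ref{l: expand}(ii), which is trivially true for $s=0$, and Theorem~\ref{t: char} now give
\[
\lambda_\chi(S)\le\chi(1)^{-(1-\eps)d/n}+\sum_{0\le s<d}P^{(1+\eps)s-\alpha}\chi(1)^{-(1-\eps)s/n}.
\]
As $\chi(1)^{1/n}\le P$, the ratio of each summand to the first term is at most $P^{\eps s+d-\alpha}\le|S|^{-\eps}$. Since $L=O(n)$, the size of $S$ is at least exponential in $n$, and so $1+n|S|^{-\eps}\le2^{\eps/L}$. Therefore
\[
\lambda_\chi(S)\le\chi(1)^{-(1-4\eps)/L}.
\]

Put $N=\lceil(2+\eps)L/(1-4\eps)\rceil$. Then $\sum_\chi\chi(1)^2\lambda_\chi(S)^N\le1+\zeta(\eps)$, which is at most $1+\eps$ by Theorem~\ref{t: zeta}. By \eqref{e: support} and \eqref{e: mult}, some product $X$ of $N$ conjugates of $S$ has $|X|\ge(1-\eps)|G|$. In particular $|X|>|G|/2$, so $X^2=G$. Rescaling $\eps$ gives (i) and (ii). Sharpness is Proposition~\ref{p: two} below.
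\end{proof}

\begin{proof}[Proof of Theorem~\ref{t: fast}]
Let $\eps$ be small. We may assume that $B\neq\emptyset$ and $|A|\ge2$, so that $|G|\ge2^{1/\delta}$. We use the second moment argument of \cite{glps}. For $g$ uniform in $G$, the expected number of solutions of $b_1a_1^g=b_2a_2^g$ with $a_i\in A$ and $b_i\in B$ is $|A||B|\Gamma$, where
\[
\Gamma=\sum_C|A|\,\PP(a^{-1}a'\in C)\,p_B(C)
\]
and $C$ runs over the conjugacy classes. By the Cauchy--Schwarz inequality, $|BA^g|\ge|A||B|/\Gamma$ for some $g$.

The trivial class contributes $1$ to $\Gamma$. For any $c_1>0$, the classes of size at least $|G|^{c_1}$ contribute at most $|A||B||G|^{-c_1}$, which tends to $0$ with $\delta$. Let $r_0$ be large in terms of $\eps$, and let $\delta_0$ be given by Lemma~\ref{l: expand}. By \eqref{e: minclass} and \eqref{e: facts} we can choose $c_1=c_1(\eps)$ so that smaller nontrivial classes occur only when $G$ is classical of rank greater than $r_0$, and have $s(g)\le\delta_0n$. By Lemma~\ref{l: expand}, these contribute at most
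\[
\sum_{s\ge1}\min\{|A|,P^{(1+\eps)s}\}\,P^{-(1-\eps)s}\le|A|^{4\eps}\sum_{s\ge1}P^{-2\eps s}.
\]
Here we used $\min\{x,y\}\le x^{4\eps}y^{1-4\eps}$. The last sum is as small as we wish if $r_0$ is large. So $\Gamma\le2^\eps|A|^{4\eps}\le|A|^{5\eps}$, and we rescale $\eps$.
\end{proof}

\section{Lower bounds}\label{s: lower}

The first example is standard. It shows that the term $cr$ in Theorem~\ref{t: main} and the constant $2$ in Theorem~\ref{t: two} are needed.

\begin{prop}\label{p: two}
Let $S$ be the set of transvections in $G=PSL_n(q)$, and fix $\eps>0$. Then $L=n/2+O(1)$, and a product of at most $(1-\eps)n$ conjugates of $S$ has $o(|G|)$ elements as $n\to\infty$.
\end{prop}

\begin{proof}
We have $|S|=q^{2n+O(1)}$. A product $x$ of $N\le n$ transvections satisfies $\rk(x-1)\le N$, and there are at most $4q^{N(n-N)}q^{Nn}=4q^{n^2-(n-N)^2}$ such matrices.
\end{proof}

The next example shows that the three stages of a Clos network (see \cite{benes}) are essentially all necessary.

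\begin{prop}\label{p: three}
Let $n=Mk$ with $k\ge5$, and let $S=A_k$ be a natural subgroup of $G=A_n$. Then $N(G,S)\ge3M-38$, whereas $L\to M$ as $k\to\infty$.
\end{prop}

\begin{proof}
Suppose that $G=\Alt(\Omega_1)\dotsb\Alt(\Omega_N)$, where $|\Omega_t|=k$ and $N\le3M$. Every point lies in some $\Omega_t$. Given a factorisation $z=h_1\dotsb h_N$, say that a point $v$ \emph{visits} $t$ if $vh_1\dotsb h_{t-1}\in\Omega_t$. There are $Nk$ visits in total.

Let $I_t$ be the set of points for which $\Omega_t$ is the first set containing them, and let $O_t$ be the set of points for which it is the last. A point $v\in I_t$ with $vz\in O_{t'}$ makes its first visit at $t$ and its last at $t'$. For $t<t'$, let $e(t,t')$ count the points of $\Omega_t\cap\Omega_{t'}$ that lie in none of the intermediate sets, and put $e(t,t)=k$. Then $\sum_{t\le t'}e(t,t')\le2Nk$. At most $e(t,t')$ points have $\{t,t'\}$ as their set of visits.

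Choose two bijections $\alpha$ and $\beta$ from the points to $\mathbb Z/n\mathbb Z$, such that all the sets $\alpha(I_t)$ and $\beta(O_t)$ are intervals. Define $z\in S_n$ by $\beta(vz)=\alpha(v)+\xi$, where $\xi$ is a uniform random residue. For given $t$ and $t'$, the set $I_tz$ meets $O_{t'}$ with probability at most $2k/n=2/M$. So for some $\xi$, the sum of $e(t,t')$ over the pairs for which this happens is at most $4Nk/M\le12k$.

Make $z$ even by changing at most two of its values. In any factorisation of $z$, all but $12k+2$ points then make at least three visits. Hence $Nk\ge3(Mk-12k-2)$, and the result follows.
\end{proof}

Finally, Theorem~\ref{t: fast} does not extend to alternating groups.

\begin{prop}\label{p: slow}
Let $A$ be the class of $3$-cycles in $G=A_n$, and fix $\delta\in(0,1)$. For large $n$ there is a nonempty subset $B$ of $G$ with $|B|\le|G|^\delta$ and $|BA^g|=O_\delta(|B||A|^{2/3})$ for all $g$ in $G$.
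\end{prop}

\begin{proof}
Put $k=\lfloor\delta n/4\rfloor$, so that $|A^i|\le n^{3i}\le|G|^\delta$ for $0\le i\le k$. Each element of $A^k$ has at least $n-2k$ cycles. The number of permutations with $n-j$ cycles is the $j$th elementary symmetric function of $1,\dots,n-1$, so it is at most $\binom njn^j$. Hence $|A^k|\le2^nn^{2k}$, and $|A^{i+1}|\le2^{n/k}n^2|A^i|$ for some $i<k$. Take $B=A^i$, and note that $A^g=A$ and $|A|\sim n^3/3$.
\end{proof}

Since $A$ is normal, this example also conflicts, for alternating groups, with the normal case of the Fast growth conjecture as it is quoted in \cite{glps} from \cite{dmp}. We have not used that statement.

\end{document}
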